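\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inp}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tub}{Tub}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[The spectral theorem for random diffeomorphisms]{Linear growth of Lyapunov exponents and metric entropy of random conservative diffeomorphisms in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

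\begin{document}

\begin{abstract}
We prove a spectral theorem for random walks on groups of volume-preserving or symplectic diffeomorphisms of a closed manifold of any dimension. Stop the walk at time $n$ and iterate the resulting diffeomorphism forever. We show that almost surely all Lyapunov exponents of this single map, divided by $n$, converge in $L^1$ to those of the walk. In particular, its metric entropy is eventually positive and grows linearly, and it is nonuniformly hyperbolic on a set whose volume tends to one. We assume that the motions of finitely many frames have densities and that the walk has no zero exponent. The second assumption is automatic in the symplectic case.

The noise may be finite-dimensional. The theorem applies to stochastic flows driven by finitely many vector fields, and to explicit finite-parameter families of analytic Hamiltonian maps.

\noindent{\bf Keywords.} Random walk, spectral theorem, Lyapunov exponent, metric entropy, stochastic flow

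\noindent{\bf MSC classes:} 37D25, 37H15, 37A35, 60B15
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $d\ge2$ carrying either a volume form or a symplectic form, and $\vol$ is the associated probability measure. $\D$ is the group of $C^\infty$ diffeomorphisms preserving the form, and $G$ is $\mathrm{SL}_d(\R)$ or $\mathrm{Sp}_d(\R)$, accordingly. $\mu$ is a Borel probability measure on $\D$, the maps $f_1,f_2,\ldots$ are independent with law $\mu$, and
\[
w_n=f_n\circ\cdots\circ f_1 .
\]

A \emph{spectral theorem} for a random walk says that the element $w_n$, when iterated, expands at the rate predicted by the walk. For products of matrices it compares eigenvalues with singular values; see Guivarc'h \cite{Gui} and Aoun and Sert \cite{AS}. For groups acting with hyperbolic features it compares translation length with drift. After the work of Maher and Tiozzo \cite{MT} and of Dahmani and Horbez \cite{DH}, the following form was obtained by Baik, Choi and Kim.

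\begin{thm}[\cite{BCK}]\label{thm:BCK}
Consider a non-elementary random walk with finite first moment, either on a countable group of isometries of a separable geodesic Gromov hyperbolic space or on a mapping class group acting on Teichm\"uller space. Then almost surely the translation length of the $n$-th element, divided by $n$, converges to the drift.
\end{thm}

Thus a random mapping class is eventually pseudo-Anosov, and the entropy of its pseudo-Anosov representative obeys a law of large numbers. We ask the same question about diffeomorphisms themselves. Here the two sides of the comparison are of very different difficulty. Positivity of the exponents of a random walk follows from soft criteria \cite{Led}. For a single conservative diffeomorphism without invariant cone fields, it is the positive metric entropy problem. Nonzero exponents exist on every manifold by special constructions \cite{DP}, but in the absence of domination they can be destroyed by $C^1$-small perturbations \cite{BV}. The idea of bounding mean deterministic exponents by random ones was explored in \cite{LSSW}.

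We need one definition. Let $P$ be the principal $G$-bundle of frames of $M$ adapted to the form. Let $P^{(Q)}\subseteq P^Q$ be the set of $Q$-tuples of frames based at distinct points; $\D$ acts on it by derivatives. We write $\|f\|_r$ for the maximum of $2$ and the $C^r$ norms of $f$ and $f^{-1}$.

\begin{definition}\label{dfn:diffusive}
The measure $\mu$ is \emph{diffusive} if the following hold.
\begin{enumerate}
\item For every $r$ there is $p>0$ with $\int\|f\|_r^p\,d\mu<\infty$.
\item For every $Q$ and every compact $\mathcal C\subseteq P^{(Q)}$ there is $N$ such that the laws of $w_N\mathbf p$ and $w_N^{-1}\mathbf p$, for $\mathbf p\in\mathcal C$, have uniformly integrable densities with respect to a smooth measure on $P^Q$.
\end{enumerate}
\end{definition}

Since $N$ may depend on $Q$, a diffusive measure can be supported on a finite-dimensional family of maps. For diffusive $\mu$, the Lyapunov exponents $\lambda_1\ge\cdots\ge\lambda_d$ of the walk are constants (Lemma \ref{lem:simple}). For a single $f\in\D$, let $\lambda_1(f,x)\ge\cdots\ge\lambda_d(f,x)$ be its Lyapunov exponents at $x$. Our main result is the following.

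\begin{theorem}\label{thm:A}
Let $\mu$ be diffusive and suppose that $\lambda_k\neq0$ for all $k$. Then for almost every sample path and every $k$,
\[
\lim_{n\to\infty}\int_M\Big|\frac1n\lambda_k(w_n,x)-\lambda_k\Big|\,d\vol(x)=0 .
\]
The assumption $\lambda_k\ne0$ holds automatically in the symplectic case, and also when $d$ is even and $\mu$ is symmetric.
\end{theorem}

Pesin's entropy formula \cite{Pes} now gives the smooth counterpart of eventually pseudo-Anosov behavior.

\begin{cor}[Eventually chaotic behavior]\label{cor:entropy}
In the setting of Theorem \ref{thm:A}, almost surely
\[
\lim_{n\to\infty}\frac1n h_{\vol}(w_n)=\sum_{\lambda_k>0}\lambda_k>0,
\]
and the set where all Lyapunov exponents of $w_n$ are nonzero and simple has volume tending to $1$.
\end{cor}

Theorem \ref{thm:A} is also a statement about translation lengths. The group $\D$ acts isometrically on the CAT(0) space of $L^2$ Riemannian metrics compatible with the form. We normalize the distance so that $f$ moves a smooth base metric by $(\int\sum_k\log^2s_k(Df)\,d\vol)^{1/2}$, where $s_k$ denotes singular values. The translation length is then $\tau(f)=(\int\sum_k\lambda_k(f,x)^2\,d\vol)^{1/2}$. Along almost every sample path the functions $\lambda_k(w_n,\cdot)/n$ are uniformly bounded, so we obtain the following.

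\begin{cor}[Spectral theorem on the space of metrics]
In the setting of Theorem \ref{thm:A}, $\tau(w_n)/n$ converges almost surely to the drift $(\sum_k\lambda_k^2)^{1/2}$.
\end{cor}

The closest earlier results concern surfaces. Dolgopyat, Fayad and Okunev \cite{DFO} study the iterates of $w_n$ for finitely supported area-preserving walks that are uniformly expanding on average. They prove correlation bounds and limit theorems for up to $e^{\alpha n}$ iterates. Theorem \ref{thm:A} has a different hypothesis on $\mu$, and it controls infinitely many iterates in any dimension. Positive metric entropy of the standard map at large parameters was recently proved in \cite{OAI}; see also Slijep\v{c}evi\'c \cite{Sli}. Earlier, Berger and Turaev \cite{BT} produced positive metric entropy by perturbation near elliptic points, and Blumenthal, Xue and Young \cite{BXY} treated the standard map with fresh noise at every step.

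Our second theorem supplies diffusive measures. We say that vector fields $V_1,\ldots,V_s$ preserving the form \emph{generate jets} if, on every finite subset of $M$, the Lie algebra that they generate realizes all $1$-jets of vector fields preserving the form.

\begin{theorem}\label{thm:B}
Suppose that $V_1,\ldots,V_s$ generate jets. Then the following measures are diffusive.
\begin{enumerate}
\item The law of the time-one map of $dx=V_0(x)\,dt+\sum_iV_i(x)\circ dB^i_t$, where $V_0$ is any smooth vector field preserving the form.
\item When $M$ and the $V_i$ are real analytic, the law of $\exp(t_sV_s)\circ\cdots\circ\exp(t_1V_1)$, where $(t_1,\ldots,t_s)$ has a compactly supported density.
\end{enumerate}
\end{theorem}

\begin{cor}[Sinusoidal shears]\label{cor:shears}
Let $d$ be even, let $\mathsf J$ be the standard symplectic matrix, and let $a>0$. On $\R^d/\Z^d$, compose in a fixed order the shears
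\[
x\mapsto x+t\sin(2\pi k\cdot x)\,\mathsf Jk,\qquad x\mapsto x+t\cos(2\pi k\cdot x)\,\mathsf Jk,
\]
for $0\neq k\in\{-1,0,1\}^d$, with independent amplitudes $t$ uniform in $[-a,a]$. The law $\mu$ of this composition satisfies the conclusions of Theorem \ref{thm:A} and Corollary \ref{cor:entropy}.
\end{cor}

Two cases are not covered. Measures with countable support are not diffusive. Symmetric walks in odd dimension have a zero exponent, and Proposition \ref{prop:bridge} does not apply to them.

We borrow the outline of the proof from the work on the standard map \cite{OAI, Sli}. That work measures the deficit from full growth and combines two inputs: near-total cancellation of growth is rare, and a stretch of nearly full growth makes its two ends almost independent. Propositions \ref{prop:fold} and \ref{prop:bridge} play these two roles here. The times at which we cut an orbit are modeled on the persistent joints of \cite{MT, BCK}, and their use is a form of the avalanche principle \cite{GS}. Our use of polynomial approximation goes back to Yomdin \cite{Yom}.

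The main new step is the cancellation estimate. A word of length $n$ has to rule out cancellation at infinitely many time scales, in a setting where no formula for the derivative is available. We restrict the dynamics to a short segment and zoom in. At most scales, the whole orbit between the two cancelling stretches, however long, is described by polynomials of bounded degree. There are so few such descriptions that one union bound excludes them all. A second ingredient is a short argument that turns the two inputs into an inequality $e\le C'e^2+o(1)$ for the mean deficit, valid at every time scale.

\section{Preliminaries}

We fix a Riemannian metric compatible with the form, and a finite atlas with smooth orthonormal adapted frames on its charts. An unadorned $C$ denotes a constant that depends only on $M$ and $\mu$ and may change from line to line.

\subsection{Singular values}

Let $T\neq 0$ be a linear map of Euclidean spaces with singular values $s_1(T)\ge s_2(T)\ge\cdots$. Put $\gr(T)=s_2(T)/s_1(T)$, and choose unit vectors with $T\inp(T)=\|T\|\out(T)$.

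\begin{lem}\label{lem:linear}
Let $S,T$ be invertible and $B$ be arbitrary. Then
\begin{equation}\label{eqn:rankOne}
\left|\frac{\|SBT\|}{\|S\|\|T\|}-|\langle\inp(S),B\out(T)\rangle|\right|\le(\gr(S)+\gr(T))\|B\|.
\end{equation}
Moreover,
\begin{equation}\label{eqn:inOut}
\begin{aligned}
\sin\angle(\inp(ST),\inp(T))&\le\gr(T)\,\|S\|\|T\|/\|ST\|,\\
\sin\angle(\out(ST),\out(S))&\le\gr(S)\,\|S\|\|T\|/\|ST\|.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The map $T/\|T\|$ is within $\gr(T)$ of $v\mapsto\langle v,\inp(T)\rangle\out(T)$, which gives \eqref{eqn:rankOne}. The component of $\inp(ST)=T^*S^*\out(ST)/\|ST\|$ orthogonal to $\inp(T)$ has length at most $s_2(T)\|S\|/\|ST\|$. The last inequality is dual to this one.
\end{proof}

Let $W$ be the irreducible representation of $G$ whose highest weight is the sum of the fundamental weights. We give it the usual inner product, for which orthogonal matrices act isometrically and positive diagonal matrices act symmetrically. Derivatives of elements of $\D$ act on the associated Euclidean bundle. If $d'$ is the rank of $G$, then
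\begin{equation}\label{eqn:W}
\|T\|_W=\|T^{-1}\|_W=\prod_{k=1}^{d'}\|{\wedge^k}T\|\ge1,\qquad \gr_W(T)=\max_{k<d}\frac{s_{k+1}(T)}{s_k(T)} .
\end{equation}

The functions $g\mapsto\langle v,gv'\rangle$, for unit vectors $v,v'\in W$, form a compact family of analytic functions on $G$. By irreducibility, their order of vanishing at any point is at most $\dim W$. The sublevel estimate for functions with a nonvanishing derivative of bounded order therefore gives $\alpha=\alpha(W)>0$ such that, for every compact $G_0\subseteq G$,
\begin{equation}\label{eqn:sublevel}
\mathrm{Haar}\{g\in G_0:|\langle v,gv'\rangle|\le\epsilon\}\le C_{G_0}\,\epsilon^{\alpha}.
\end{equation}

\subsection{Random walks}

From now on until Section \ref{sec:flows}, $\mu$ is diffusive. The next lemma is of a classical type; compare \cite{GR}.

\begin{lem}\label{lem:simple}
The volume is ergodic for the walk, and $\lambda_1>\cdots>\lambda_d$.
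\end{lem}

\begin{proof}
Take $N$ from Definition \ref{dfn:diffusive} for $Q=1$ and the set of orthonormal frames. The law of $w_Nx$ is weakly continuous in $x$ and has uniformly integrable densities. Hence $x\mapsto\Prob(w_Nx\in E)$ is continuous for every Borel set $E$. If $E$ is invariant, this function equals $1_E$ almost everywhere. As $M$ is connected, $E$ is null or conull.

We use Ledrappier's theorem \cite{Led}: if a log-integrable linear cocycle over a stationary Markov chain has only one Lyapunov exponent, then there are probability measures $\pi_y$ on its projectivized fibers, depending only on the state $y$, that are almost surely carried to one another.

Suppose that some exponent is multiple. The flag of sums of fast Oseledets spaces depends only on the past. So the pair $y$ consisting of the position and this flag is a stationary Markov chain. Apply the theorem to the graded piece $V$ of the multiple exponent, and fix a typical $y$. The frames over a given flag form a coset of a parabolic subgroup $H\le G$. The image of a frame under $w_N$ has a density. By Fubini's theorem, a subset of positive measure of one coset therefore carries $\pi_y$ to one and the same measure. Hence the stabilizer of $\pi_y$ in $H$ has positive Haar measure and is open. But the identity component of $H$ acts on $V$ through a group containing $\mathrm{SL}(V)$ or $\mathrm{Sp}(V)$, and these preserve no probability measure on $\mathbb P(V)$.
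\end{proof}

In the symplectic case, and for symmetric $\mu$, we have $\lambda_k=-\lambda_{d+1-k}$. So the lemma proves the last sentence of Theorem \ref{thm:A}.

We now assume that no exponent vanishes. Let $u$ be the number of positive exponents, and put
\[
\beta=\min\Big(\min_k|\lambda_k|,\ \min_{k<d}(\lambda_k-\lambda_{k+1})\Big),\qquad \chi=\sum_{k=1}^{d'}(\lambda_1+\cdots+\lambda_k).
\]
The number $\eta_0>0$ will always be small compared with $\beta$. Constants $C_A$ may depend on $A$ and $\eta_0$.

\subsection{Regular sequences}

Let $T_0,\ldots,T_{N-1}$ be invertible maps between successive $d$-dimensional Euclidean spaces. Write $T^{i\to j}=T_{j-1}\cdots T_i$ and $T^j=T^{0\to j}$. We call the sequence \emph{$A$-regular} if, for all $j$ and $k$,
\[
\|T_j^{\pm1}\|\le Ae^{\eta_0j},\qquad|\log s_k(T^j)-\lambda_kj|\le\log A+\eta_0j .
\]
The following is a finite version of Ruelle's estimates \cite{Rue}.

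\begin{lem}\label{lem:regular}
For an $A$-regular sequence and $0\le i\le j\le N$, we have:
\begin{enumerate}
\item $\|{\wedge^k}T^{i\to j}\|\,\|{\wedge^k}T^i\|\le C_Ae^{C\eta_0i}\|{\wedge^k}T^j\|$;
\item $|T^jv|\le C_Ae^{-\beta j/2}|v|+C_Ae^{C\eta_0N}|T^Nv|$ for every vector $v$;
\item $\sin\angle(\inp(\wedge^uT^j),\inp(\wedge^uT^N))\le C_Ae^{-\beta j/2}$.
\end{enumerate}
Moreover, for $0<\theta\le1/2$ there is $\rho'=\rho'(A,\eta_0,\theta)>0$ such that:
\begin{enumerate}
\item[(4)] if $\|\tilde T_j-T_j\|\le\rho' e^{-\beta j/5}$ for all $j$, then $\|{\wedge^k}\tilde T^j-{\wedge^k}T^j\|\le\theta\|{\wedge^k}T^j\|$ for all $j,k$, and $(\tilde T_j)$ is $4A$-regular.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_1(j),\ldots,e_d(j)$ be the right singular vectors of $T^j$. For $l<l'$,
\[
s_l(T^j)\,|\langle e_l(j),e_{l'}(j+1)\rangle|\le|T^je_{l'}(j+1)|\le\|T_j^{-1}\|\,s_{l'}(T^{j+1}).
\]
Together with the symmetric estimate for $l>l'$, this gives
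\[
|\langle e_l(j),e_{l'}(j+1)\rangle|\le C_Ae^{-(|\lambda_l-\lambda_{l'}|-3\eta_0)j}.
\]
Fix $k$. Put $\omega_l=\lambda_l-\lambda_k-4\eta_0(k-l)$ for $l\le k$ and $\omega_l=0$ for $l>k$. The norms $|v|_j=\max_le^{\omega_lj}|\langle v,e_l(j)\rangle|$ satisfy $|v|_j\le(1+C_Ae^{-\eta_0j})|v|_{j+1}$. Since $|e_k(N)|_N=1$, it follows that $|T^je_k(N)|\le C_Ae^{(\lambda_k+C\eta_0)j}$. Define $D$ by $De_k(N)=e^{\lambda_k}e_k(N)$. Then
\begin{equation}\label{eqn:normalForm}
T^j=R_jD^j,\qquad\|R_j^{\pm1}\|\le C_Ae^{C\eta_0j},
\end{equation}
where the bound on $R_j^{-1}$ comes from the bound on $R_j$ and the lower bound on its determinant.

For (2), split $v$ into its components along the first $u$ and the last $d-u$ vectors $e_k(N)$. Their images under $T^N$ are orthogonal, and we apply \eqref{eqn:normalForm} to each.

For (1) we may take $N=j$, so that $T^{i\to j}=T^jD^{-i}R_i^{-1}$. Consider a basis $k$-vector other than the top one, and let $b\geq\beta$ be the amount by which its exponent falls short of $\lambda_1+\cdots+\lambda_k$. The map $\wedge^kT^j$ stretches it by at most $C_Ae^{-(b-C\eta_0)j}\|{\wedge^k}T^j\|$, and we may replace $j$ by $i$ in this exponential. Thus
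\[
\|{\wedge^k}(T^jD^{-i})\|\le C_Ae^{-(\lambda_1+\cdots+\lambda_k-C\eta_0)i}\|{\wedge^k}T^j\|,
\]
and (1) follows. Item (3) follows by summing \eqref{eqn:inOut}.

For (4), write
\[
{\wedge^k}\tilde T^j-{\wedge^k}T^j=\sum_{i<j}{\wedge^k}T^{i+1\to j}\,({\wedge^k}\tilde T_i-{\wedge^k}T_i)\,{\wedge^k}\tilde T^i .
\]
By (1), the relative errors $\theta_j$ satisfy $\theta_j\le\sum_{i<j}C_A\rho' e^{-\beta i/10}(1+\theta_i)$. Gronwall's inequality finishes the proof.
\end{proof}

We also record a covering lemma. A function $F$ of integer intervals is \emph{superadditive} if $F(i,j)\ge F(i,t)+F(t,j)$ for $i\le t\le j$.

\begin{lem}\label{lem:covering}
Let $F\ge0$ be superadditive. The union of the intervals $[i,j]\subseteq[a,b]$ with $F(i,j)\ge\theta(j-i)>0$ has length at most $2F(a,b)/\theta$.
\end{lem}

\begin{proof}
A minimal subcover splits into two families of disjoint intervals.
\end{proof}

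\section{Regular orbits and their geometry}

This section is deterministic. We fix a sequence $(g_j)_{j\in\Z}$ in $\D$ and write orbits as $x_0=x$, $x_{j+1}=g_j(x_j)$. Let $T^{i\to j}(x)$ be the derivative from step $i$ to step $j$ along the orbit of $x$, and $T^j=T^{0\to j}$. Each forward statement has a backward version, obtained from the inverse maps and the exponents $-\lambda_d>\cdots>-\lambda_1$.

\subsection{Independence of the past and the future}

\begin{prop}\label{prop:bridge}
For every $A$ there are $C_A$ and $N_A$ with the following property. Suppose that $\|g_j\|_2\le Ae^{\eta_0|j|}$ for all $j$. Let $\mathcal N^+$ and $\mathcal N^-$ be finite sets of integers $\ge N_A$, in each of which distinct elements differ by a factor of at least $2$. Let $E\subseteq M$ be measurable, and suppose that each $x\in E$ has $N^\pm(x)\in\mathcal N^\pm$ such that:
\begin{enumerate}
\item the derivatives along the orbit of $x$ are $A$-regular for $N^+(x)$ steps forward and for $N^-(x)$ steps backward;
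\item $\|{\wedge^u}T^{-j\to j}(x)\|\ge A^{-d}e^{-d\eta_0j}e^{2j(\lambda_1+\cdots+\lambda_u)}$ for $0\le j\le N_A$.
\end{enumerate}
Then there are measurable sets $E^\pm$ with
\[
\vol(E)\le C_A\vol(E^+)\vol(E^-),
\]
such that every $y\in E^\pm$ has some $x\in E$ with $\|T^{\pm j}(y)\|_W\le C\|T^{\pm j}(x)\|_W$ for $0\le j\le N^\pm(x)$.
\end{prop}

\begin{proof}
We choose $\theta$ and then $\rho$ small in terms of $A$, and then $N_A$ large. For $x\in E$, $N_A\le N\le N^+(x)$ and $a\le4$, let $\Tub^+(x,N,a)$ be the set of $y$ with
\[
d(y_j,x_j)\le a\rho e^{-\beta j/4}\quad(0\le j\le N),\qquad d(y_N,x_N)\le ae^{-\beta N/3}.
\]
Put $v^+(x,N)=e^{-u\beta N/3}/\|{\wedge^u}T^N(x)\|$. Define $\Tub^-$ and $v^-$ backward, with $d-u$ in place of $u$.

We work in exponential charts along the orbit of $x$. Lemma \ref{lem:regular}(4) applies to the derivatives $\tilde T_j$ along any orbit in the tube. It also applies to the averaged derivatives $\tilde T_j$ for which two such orbits satisfy $y'_{j+1}-y_{j+1}=\tilde T_j(y'_j-y_j)$. Applying Lemma \ref{lem:regular}(2) to the averaged derivatives, we get
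\begin{equation}\label{eqn:nested}
\Tub^+(x,N',1)\subseteq\Tub^+(x,N,1)\qquad\text{if }2N\le N'\le N^+(x).
\end{equation}
Let $\pi^+$ be the orthogonal projection onto the span of the top $u$ left singular vectors of $T^N(x)$. Let $\pi^0$ be the projection onto the span of its last $d-u$ right singular vectors.

\begin{claim}
$\vol\Tub^+(x,N,1)\ge v^+(x,N)/C_A$.
\end{claim}

\begin{proof}[Proof of the Claim]
Consider $\Psi(y)=(\pi^+y_N,\pi^0y)$ on the tube. The singular subspaces of $\tilde T^N$ corresponding to $\pi^+$ and $\pi^0$ are close to those of $T^N$, by Lemma \ref{lem:regular}(4) for $k=u$. Hence every tangent vector $v$ satisfies
\[
|\tilde T^Nv|\le C|\pi^+\tilde T^Nv|+e^{-\beta N/2}|v|,\qquad|v|\le C|\pi^0v|+|\tilde T^Nv| .
\]
In particular $\Psi$ is a local diffeomorphism. Suppose that $|\pi^+\tilde T^Nv|\le ce^{-\beta N/3}$ and $|\pi^0v|\le c$. Then $|\tilde T^Nv|\le Cce^{-\beta N/3}$, and $|\tilde T^jv|\le C_Ace^{-\beta j/4}$ by Lemma \ref{lem:regular}(2). So for small $c$, the radial segments in the product of the balls of radii $ce^{-\beta N/3}$ and $c$ lift through $\Psi$ to paths that never leave $\Tub^+(x,N,1/2)$. The image of $\Psi$ therefore contains this product. The Jacobian of $\Psi$ is at most $2\|{\wedge^u}T^N(x)\|$, and the claim follows.
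\end{proof}

\begin{claim}
$\vol\big(\Tub^+(x,N,4)\cap\Tub^-(x,N',4)\big)\le C_A\,v^+(x,N)\,v^-(x,N')$.
\end{claim}

\begin{proof}[Proof of the Claim]
By assumption (2) and \eqref{eqn:rankOne}, for $j\le N_A$ we have
\[
|\inp(\wedge^uT^j)\wedge\inp(\wedge^{d-u}T^{-j})|\ge C_A^{-1}e^{-C\eta_0j}-C_Ae^{-\beta j/2}.
\]
Fix $j$ large in terms of $A$ and apply Lemma \ref{lem:regular}(3). We obtain
\[
|\inp(\wedge^uT^N)\wedge\inp(\wedge^{d-u}T^{-N'})|\ge1/C_A,
\]
with a constant independent of $\theta$. Let $\pi^-$ be the backward analogue of $\pi^+$. For small $\theta$, Lemma \ref{lem:regular}(4) shows that the linear map $(\pi^+\tilde T^N,\pi^-\tilde T^{-N'})$ has determinant at least $\|{\wedge^u}T^N\|\,\|{\wedge^{d-u}}T^{-N'}\|/C_A$ in absolute value. For averaged derivatives, this shows that $y\mapsto(\pi^+y_N,\pi^-y_{-N'})$ is injective on the intersection. For true derivatives, it bounds the Jacobian from below. The image lies in a product of balls of radii $4e^{-\beta N/3}$ and $4e^{-\beta N'/3}$.
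\end{proof}

Choose a maximal disjoint family of tubes $\Tub^+(z,N^+(z),1)$ with $z\in E$, selecting them in order of increasing $N^+(z)$. Let $E^+$ be their union, and define $E^-$ likewise. The comparison of norms follows from Lemma \ref{lem:regular}(4) and \eqref{eqn:W}.

For $x\in E$, the tube $\Tub^+(x,N^+(x),1)$ meets a selected tube with center $z$ and $N:=N^+(z)\le N^+(x)$. By \eqref{eqn:nested},
\[
x\in\Tub^+(z,N,2)\subseteq\Tub^+(x,N,4),
\]
and $v^+(x,N)\le Cv^+(z,N)$. We assign a backward center $z'$ to $x$ in the same way. By the two claims, the points assigned to a given pair $(z,z')$ lie in a set whose volume is at most $C_A$ times the product of the volumes of the two selected tubes. It remains to sum over the pairs.
\end{proof}

\subsection{Expanded curves}

For a curve $\gamma_0$ we write $\gamma_{j+1}=g_j\circ\gamma_j$. Higher derivatives are taken in charts of the fixed atlas.

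\begin{lem}\label{lem:curve}
For $r\ge2$ there is $C_r\geq10$ such that the following holds if $\eta_0\le1/C_r$. Let $A\ge2$, $k\geq 0$ and $\epsilon\le A^{-2C_r}$. Put $A_j=Ae^{\eta_0(k-j)}$ and $\epsilon_j=\epsilon e^{-\lambda_1(k-j)}$. Let $\gamma_0:[-1,1]\to M$ be affine in a chart, and suppose that for $0\le i\le j\le k$,
\[
\|g_j\|_r\le A_j,\qquad\|T^{i\to j}(\gamma_0(0))\|\le A_ie^{\lambda_1(j-i)},\qquad|\gamma_j'(0)|\le A_j\epsilon_j .
\]
Then $|\gamma_j^{(p)}|\le A_j^{C_r}\epsilon_j^{\,p}$ on $[-1,1]$ for $1\le p\le r$ and $0\le j\le k$.
\end{lem}

\begin{proof}
Suppose that, on some interval around $0$, every $\gamma_j'$ differs from $\gamma'_j(0)$ by at most $A_j\epsilon_j$. On this interval $Dg_j\circ\gamma_j$ varies by at most $CA_j^2\epsilon_j$. Since $\sum_jA_j^3\epsilon_j$ is small, Gronwall's inequality gives $\|T^{i\to j}\|\le CA_ie^{\lambda_1(j-i)}$ on the whole interval.

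For $p\ge2$, the derivative $\gamma_{i+1}^{(p)}$ equals $Dg_i\,\gamma_i^{(p)}$ plus terms involving derivatives of $\gamma_i$ of orders less than $p$ and of total order $p$. By induction on $p$, these terms are at most $A_i^{C_p}\epsilon_i^{\,p}$. As $\gamma_0^{(p)}=0$,
\[
|\gamma_j^{(p)}|\le\sum_{i<j}CA_ie^{\lambda_1(j-i)}A_i^{C_p}\epsilon_i^{\,p}\le A_j^{C'_p}\epsilon_j^{\,p}.
\]
Here the sum is dominated by its last term because $p\ge2$ and $\eta_0$ is small. The case $p=2$ strictly improves the initial supposition. By continuity, the supposition holds on $[-1,1]$.
\end{proof}

If $|\gamma_k'(0)|=\epsilon$, the lemma shows that $\gamma_k'$ varies by a small fraction of its length. We then call $\gamma_k$ \emph{almost straight}.

\section{Random walks on diffeomorphism groups}

\subsection{Blocks and deficits}\label{subsec:blocks}

The proof uses parameters chosen in the order
\[
\zeta,\quad c_1,\quad J_1,\quad J,\quad r,\quad\eta_0,\quad(\Lambda,c_2),\quad A,\quad Q,\quad\delta,\quad\eta_1,\quad\eta .
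\]
The capital letters and $r$ are large, and the others are small, in terms of $\mu$ and the preceding parameters. We write $C'$ for constants that may depend on all of them. No parameter depends on $n$, which is always assumed large.

Let $m=\lfloor\sqrt n\rfloor$ and $K=\lfloor n/m\rfloor$. Cut $f_1,\ldots,f_n$ into $K$ \emph{blocks}. The first $K-1$ blocks have $m$ letters, and the last has between $m$ and $2m$. By Definition \ref{dfn:diffusive}(1), the exponential Chebyshev inequality and the Borel--Cantelli lemma, there is an integer $L\ge2\chi+2$, depending only on $M$ and $\mu$, such that almost surely for large $n$,
\begin{equation}\label{eqn:size}
\sum_{f\text{ in the block}}d^2\log\|f\|_1\le(L-1)m\ \text{ for every block},\qquad\max_{p\le n}\|f_p\|_{r+1}\le e^{\sqrt m}.
\end{equation}

We repeat the word periodically in both directions to obtain a sequence $(g_p)$. We use \emph{step} for an index of this sequence and \emph{time} for an index of a block. Block $l$ runs from time $l$ to time $l+1$.

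A step $k$ in a block is \emph{tempered} for an orbit if, for all steps $p\le p'$ in the block and all $l$,
\[
|\log s_l(T^{p\to p'})-\lambda_l(p'-p)|\le\log A+\eta_0\max(|p-k|,|p'-k|),
\]
and the letters of the block satisfy $\|g_p\|_{r+1}\le Ae^{\eta_0|p-k|}$. Choose $\Lambda$ with $\int(\log\|f\|_1-\Lambda)_+\,d\mu<\eta_0/8$, and put $c_2=\min(1/7,\eta_0/16\Lambda)$. A block of length $m$ is \emph{good} for an orbit if:
\begin{enumerate}
\item[(G1)] $|\log s_l(T^{p\to p'})-\lambda_l(p'-p)|\le\varepsilon_nm$ for all $l$ and all steps $p\le p'$ in it;
\item[(G2)] all but at most $c_2m$ of its steps are tempered;
\item[(G3)] its letters satisfy $\sum_p(\log\|g_p\|_1-\Lambda)_+\le\eta_0m/8$.
\end{enumerate}
The last block of the period is never called good. By the theorems of Oseledets and Birkhoff, we can choose $A$ and a sequence $\varepsilon_n\to0$ so that a random block is good for a $\vol$-random point with probability tending to $1$. The blocks are independent. Hoeffding's inequality and the Borel--Cantelli lemma then show that almost surely the volume of the set on which a block is not good, averaged over the $K$ blocks, tends to $0$.

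Give block $l$ the weight $\mathsf w_l=\chi+2d^2\varepsilon_n$ if it is good, and $\mathsf w_l=L$ otherwise. For times $i\le j$, let $T[i,j]$ be the derivative from time $i$ to time $j$, acting on $W$. Define
\[
\phi(i,j)=\frac1m\log\|T[i,j]\|,\qquad\Delta(i,j)=\sum_{i\le l<j}\mathsf w_l-\phi(i,j).
\]
The \emph{deficit} $\Delta$ is nonnegative and superadditive, and it changes by at most $2L$ when an endpoint moves by $1$. A good block has deficit at least $d^2\varepsilon_n$, and any other block has deficit at least $1$.

\begin{lem}\label{lem:deficit}
For all $l$ and all steps $p\le p'$ between the times $i$ and $j$,
\[
|\log s_l(T^{p\to p'})-\lambda_l(p'-p)|\le Cm\Delta(i,j).
\]
\end{lem}

\begin{proof}
The functions $\omega_k(p,p')=\log\|{\wedge^k}T^{p\to p'}\|-(\lambda_1+\cdots+\lambda_k)(p'-p)$, for $k\le d'$, are subadditive. Estimating block by block gives $\omega_k(p,p')\le Cm\Delta(i,j)$. On the whole interval their sum is at least $-m\Delta(i,j)$, so each is at least $-Cm\Delta(i,j)$ there. Subadditivity transfers this lower bound to subintervals. The $\omega_k$ determine all singular values.
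\end{proof}

In view of \eqref{eqn:W}, we can fix $\zeta$ so small that
\begin{equation}\label{eqn:gap}
\Delta(i,j)\le\zeta(j-i)\quad\Longrightarrow\quad\gr(T[i,j])\le e^{-\beta m(j-i)/2}.
\end{equation}

For a fixed word, we choose the block starting at time $0$ uniformly among the $K$ blocks, and call this choice the \emph{phase}. We choose the position at time $0$ according to $\vol$. Probability and expectation for these choices are written $\mathbf P$ and $\mathbf E$. The process $\Delta$ is then stationary. Put
\[
e_N=\mathbf E\Delta(0,N)/N .
\]
Our goal is to show that $e_N=o(1)$, where $o(1)$ means a quantity that tends to $0$ as $n\to\infty$ along almost every sample path, uniformly in $N$.

We first note that
\begin{equation}\label{eqn:maximal}
\mathbf P\big(\Delta(0,s)\ge\theta s\text{ for some }1\le s\le N\big)\le6e_N/\theta,
\end{equation}
and likewise backward. For $s\le N/2$, apply Lemma \ref{lem:covering} on $[0,N]$ to the starting times in $[0,N/2]$. For $s>N/2$, apply Markov's inequality to $\Delta(0,N)$.

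Within one period nothing is lost. Indeed, if time $0$ is the beginning of the word, then Oseledets' theorem and bounded convergence give
\begin{equation}\label{eqn:onePeriod}
\int\Delta(0,K-1)\,d\vol=o(K).
\end{equation}
By superadditivity, $e_N\to0$ for each fixed $N$.

\subsection{Resonances}

Here we use the densities in Definition \ref{dfn:diffusive}. A \emph{datum} is a triple $(\gamma^+,\gamma^-,B)$ of polynomials of degree less than $r$ on $[0,1]$. The first two are curves in charts of the atlas. The third has values in $\mathrm{End}(W)$ and supremum norm in $[1/2,2]$. Using the frames of the charts, we regard $B(t)$ as a map from the fiber at $\gamma^-(t)$ to the fiber at $\gamma^+(t)$. Fix an $e^{-rm}$-net $\mathcal S$ in the set of data, with $\#\mathcal S\le e^{Cr^2m}$.

Let $h^+$ and $h^-$ be two disjoint strings of $J$ consecutive blocks among the first $K-1$. Given a datum, let $X(t)$ be the derivative of $h^+$ at $\gamma^+(t)$. Let $Y(t)$ be the derivative of $h^-$ at the point that it maps to $\gamma^-(t)$. Both act on $W$. Put $\sigma=\beta Jm/10$. A parameter $t$ with $B(t)\ne0$ is
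\begin{align*}
\text{\emph{forward resonant} if }&\ \|XBY\|\le e^{-\sigma}\|X\|\|BY\|,\\
\text{\emph{backward resonant} if }&\ \|BY\|\le e^{-\sigma}\|B\|\|Y\|.
\end{align*}
A tuple $(t_1,\ldots,t_Q)$ is \emph{forward exceptional} if every $t_i$ is forward resonant and the orbits of the points $\gamma^+(t_i)$ under the letters of $h^+$ are pairwise $\delta$-separated at no fewer than $c_2^Qm/4$ of the first $J_1m$ steps. \emph{Backward exceptional} tuples are defined with backward resonance, $\gamma^-$ and the inverse of $h^-$.

\begin{prop}\label{prop:resonance}
If $Q$ is large in terms of $r$, then for every $\delta>0$ the following holds almost surely for large $n$. For all $h^\pm$ and all data in $\mathcal S$, the exceptional tuples of either kind have Lebesgue measure at most $e^{-m}$.
\end{prop}

\begin{proof}
Fix the positions of $h^\pm$, a datum and a tuple. We estimate the probability that \eqref{eqn:size} holds and the tuple is forward exceptional. Condition on the letters of $h^-$. This determines $v_i=\out(B(t_i)Y(t_i))$, and resonance implies that $|X(t_i)v_i|\le e^{-\sigma}\|X(t_i)\|$.

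Let $N$ be given by Definition \ref{dfn:diffusive} for the tuples of orthonormal frames at $\delta$-separated points, and let $\theta>0$. At a step $p$ where the points are $\delta$-separated, choose orthonormal frames measurably and push them forward by the next $N$ letters. Call $p$ \emph{smooth} if the derivatives of this push-forward have norm at most $H$, and the density of the new tuple of frames, evaluated at the outcome, is at most $H$. For $H=H(\theta,Q,\delta)$ large, this has conditional probability at least $1-\theta$. We test successive separated steps at least $N$ apart. For small $\theta$, the probability of having $c_2^Qm/4$ separated steps and no smooth one is at most
\[
\theta^{\,c_2^Qm/(4N)-1}\le e^{-\alpha Qm}.
\]

Now fix $p\le J_1m$. Write $X(t_i)=X_i''a_iX_i'$, where $X_i'$ comes from the first $p$ letters, and $a_i\in G$ comes from the next $N$ letters and is read in orthonormal frames. If $p$ is smooth, then resonance and \eqref{eqn:size} give
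\[
\Big|\Big\langle\inp(X_i''),\,a_i\frac{X_i'v_i}{|X_i'v_i|}\Big\rangle\Big|\le C'e^{-\sigma+2LJ_1m}\le e^{-m}\qquad(i=1,\ldots,Q),
\]
because $J$ is large in terms of $J_1$. Condition on all letters except these $N$. Then $X_i''$ is a function of the $i$-th position at step $p+N$. On the event that $p$ is smooth, the joint law of these positions and of the $a_i$ is bounded by $C'$ times the product of volume and Haar measures on a compact set. Integrating first in the $a_i$ and using \eqref{eqn:sublevel}, we bound the probability by $C'e^{-\alpha Qm}$.

Summing over $p$, the tuple is forward exceptional with probability at most $e^{-\alpha Qm/2}$, on the event \eqref{eqn:size}. Backward resonance implies that $|Y^*\inp(B)|\le e^{-\sigma}\|Y^*\|$. Since $Y^*$ is the derivative of $(h^-)^{-1}$ on the dual representation, the same proof applies to backward exceptional tuples.

By Fubini's theorem and Markov's inequality, the conclusion fails, while \eqref{eqn:size} holds, with probability at most $2K^2e^{Cr^2m}e^{m}e^{-\alpha Qm/2}$. For large $Q$ this is summable in $n$.
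\end{proof}

From now on we fix a sample path with all the almost sure properties above.

\subsection{Folds}

A triple of times $i\le t\le j$ with $\ell=j-i>0$ is a \emph{fold} with \emph{apex} $t$ if
\[
\Delta(i,t)\le2\eta\ell,\qquad\Delta(t,j)\le2\eta\ell,\qquad\Delta(i,j)\ge\zeta\ell .
\]
So each arm of a fold grows at nearly the full rate, but the two arms partly cancel. Each arm has length at least $\zeta\ell/4L$.

\begin{prop}\label{prop:fold}
There are $\ell_0$ and $c>0$ such that, for large $n$ and all $i\le0\le j$ with $\ell=j-i\ge\ell_0$,
\[
\mathbf P\big((i,0,j)\text{ is a fold}\big)\le e^{-c\ell}.
\]
Consequently, time $0$ is the apex of a fold with probability $o(1)$.
\end{prop}

\begin{proof}
The second assertion follows from the first, because folds of a fixed length $\ell$ with apex $0$ have probability at most $(\ell+1)e_\ell/\zeta\to0$.

Fix the phase. Choose finitely many families of short parallel segments in charts, such that for every point and every two tangent hyperplanes there, one of the segments through the point makes an angle at least $1/C$ with both. By Fubini's theorem it suffices to treat one segment $\gamma_0:[0,1]\to M$. We let $\mathcal G$ be the set of parameters $t$ such that $(i,0,j)$ is a fold for $\gamma_0(t)$, and the tangent map over each arm stretches $\gamma_0'(t)$ by at least $1/C$ times its norm. We must bound the measure of $\mathcal G$. We describe the notation on the forward arm; the backward arm is symmetric.

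For $t\in\mathcal G$ put $\rho_p=|\gamma_p'(t)|$. If block $l$ runs from step $p$ to step $p'$, put
\[
d_l=|\log(\rho_{p'}/\rho_p)-\lambda_1(p'-p)|/m .
\]
By Lemma \ref{lem:deficit}, the expression inside the absolute value is at most $Cm\Delta(l,l+1)$, and its sum over the arm is at least $-C\eta\ell m$. Hence $\sum_ld_l\le C\eta\ell$. Call a time $a$ \emph{calm} for $t$ if
\[
\Delta(a',a'')+\sum_{a'\le l<a''}d_l\le\eta_1(a''-a')\qquad\text{whenever }0\le a'\le a\le a''\le j .
\]
By Lemma \ref{lem:covering}, at most $C\eta\ell/\eta_1$ times are not calm. If $a$ is calm and $p\le p'$ are steps between such $a'$ and $a''$, then for all $l$,
\begin{equation}\label{eqn:calm}
\begin{aligned}
|\log s_l(T^{p\to p'})-\lambda_l(p'-p)|&\le C\eta_1m(a''-a'),\\
|\log(\rho_{p'}/\rho_p)-\lambda_1(p'-p)|&\le C\eta_1m(a''-a').
\end{aligned}
\end{equation}
Also, all blocks of the arm within $4J$ of a calm time are good.

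Put $b=\lceil e^m\rceil$. For each \emph{level} $q\in[0,c_1\ell]\cap\Z$, let $I_q=I_q(t)$ be the $b$-adic interval of length $b^{-q}$ containing $t$. Let $i^+(q)$ be the first time at which $\rho\ge b^q$, and let $-i^-(q)$ be the corresponding backward time. These numbers depend on $t$ and are nondecreasing in $q$. They are at most $Cc_1\ell$, and they take each value for at most $L+1$ levels. Put
\[
\mathsf a(q)=\sup_{t'\in I_q}\big\|T[-i^-(q),i^+(q)](\gamma_0(t'))\big\|\ge1 .
\]
We call the level $q$ \emph{sound} for $t$ if:
\begin{enumerate}
\item[(S1)] $i^\pm(q)>J$, and the times $\pm i^\pm(q)$ are calm;
\item[(S2)] $i^+(q)+i^-(q)$ is at distance more than $4J$ from $K\Z$;
\item[(S3)] $\mathsf a(q-s)\le e^{C_*sm}\mathsf a(q)$ for $0\le s\le q$.
\end{enumerate}

\begin{claim}\label{claim:sound}
For a suitable $C_*$ depending only on $M$ and $\mu$, at least half of the levels are sound for each $t\in\mathcal G$.
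\end{claim}

\begin{proof}[Proof of the Claim]
Condition (S1) fails for at most $CJ+C\eta\ell/\eta_1$ levels, and (S2) fails for at most $CJ(1+c_1\ell/K)$ levels. These are small fractions of $c_1\ell$. Since the intervals $I_q$ decrease, an increment of $\log\mathsf a$ is at most $Lm$ times the increment of $i^++i^-$. As $0\le\log\mathsf a\le Cc_1\ell m$, the decreases of $\log\mathsf a$ add up to at most $Cc_1\ell m$. By Lemma \ref{lem:covering}, (S3) fails for at most $Cc_1\ell/C_*$ levels.
\end{proof}

Suppose that $q$ is sound for $t_0\in\mathcal G$, and write $I=I_q(t_0)$ and $i^\pm=i^\pm(q)$. Let $C_1$ be a large integer depending only on $M$ and $\mu$. For $0\le s\le q$ put
\[
k_s^\pm=\max(0,\,i^\pm-C_1(s+1)),\qquad B_s(t)=T[-k_s^-,k_s^+](\gamma_0(t)).
\]

\begin{claim}\label{claim:polynomial}
Rescale $I$ to $[0,1]$. The images of $\gamma_0|_I$ at the times $k_1^+$ and $-k_1^-$, together with $B_1/\sup_I\|B_1\|$, are uniformly within $e^{-rm/2}$ of a datum in $\mathcal S$.
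\end{claim}

\begin{proof}[Proof of the Claim]
Suppose that $k_s^+>0$. By \eqref{eqn:calm} and the choice of $C_1$, at time $k_s^+$ the speed at $t_0$ multiplied by $|I_{q-s}|$ is at most $e^{-(s+1)m}$. By \eqref{eqn:size} and \eqref{eqn:calm}, Lemma \ref{lem:curve} applies up to this time on the interval of radius $|I_{q-s}|$ about $t_0$, with $e^{C\eta_1(s+1)m}$ in place of $A$. So after rescaling $I_{q-s}$ to unit length, all curves up to time $k_s^+$ have their first $r$ derivatives bounded by $1$. The same holds backward. For $s=1$, Taylor's formula on $I$ approximates the two curves within $e^{-rm}$.

Read the $B_s$ in the frames of charts along the orbit of $\gamma_0(t_0)$, and put
\[
a_s=\sup_{I_{q-s}}\|B_s\|,\qquad b_s=|I_{q-s}|^r\sup_{I_{q-s}}\|B_s^{(r)}\| .
\]
By \eqref{eqn:calm}, $i^\pm(q)-i^\pm(q-s)\le C(s+1)$ and $k_q^\pm=0$. Hence (S3) and \eqref{eqn:size} give
\[
a_s\le e^{C(s+1)m}a_0,\qquad b_q=0 .
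\]
We have $B_s=U_sB_{s+1}V_s$, where $U_s$ and $V_s$ are products over at most $C_1$ blocks. On the rescaled interval $I_{q-s}$, the $C^r$ norms of $U_s^{\pm1}$ and $V_s^{\pm1}$ are at most $e^{Cm}$, with $C$ independent of $r$. Indeed, the Leibniz rule produces at most $(Cm)^r$ terms. In each term the undifferentiated factors contribute at most $e^{C_1Lm}$ and the differentiated ones contribute $e^{o(m)}$, by \eqref{eqn:size}.

On the same rescaled interval, $B_{s+1}$ is bounded by $e^{Cm}a_s$ and its $r$-th derivative is bounded by $e^{-rm}b_{s+1}$. Interpolating the intermediate derivatives, we obtain
\[
b_s\le e^{Cm}(a_s+e^{-rm}b_{s+1}).
\]
For large $r$, iteration yields $b_1\le e^{Cm}a_0\le e^{Cm}\sup_I\|B_1\|$. Thus on $I$, the function $B_1$ is within $e^{-(r-C)m}\sup_I\|B_1\|$ of its Taylor polynomial of degree $r-1$.
\end{proof}

For a $b$-adic interval $I$ of level $q$, let $Z(I)$ be the union of its subintervals of level $q+r$ that contain a point of $\mathcal G$ for which $q$ is sound.

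\begin{claim}\label{claim:porous}
$|Z(I)|\le|I|/16$.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose not. In each subinterval making up $Z(I)$, choose a \emph{representative} for which $q$ is sound. Let $t_0$ be one of them, and keep the notation of Claim \ref{claim:polynomial}. The image of $I$ at time $k_0^+$ is almost straight, so the speeds at all representatives are comparable there. By \eqref{eqn:calm}, the time $i^+(q)$ of every representative is within $C$ of that of $t_0$. The same holds backward.

Let $h^+$ consist of the $J$ blocks after time $k_1^+$, and $h^-$ of the $J$ blocks before time $-k_1^-$. These blocks are good, so none is the last block of the period. By (S2), $h^+$ and $h^-$ are disjoint strings in the word.

We first produce resonances. At a representative, put $B=B_1$, let $X$ and $Y$ be the derivatives over $h^+$ and $h^-$, and put $\bar X=T[k_1^+,j]$ and $\bar Y=T[i,-k_1^-]$. The fold condition and the bound $k_1^\pm\le Cc_1\ell$ give
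\[
\|\bar XB\bar Y\|\le e^{-\zeta\ell m/2}\,\|T[i,0]\|\,\|T[0,j]\|\le e^{-\zeta\ell m/4}\|\bar X\|\|\bar Y\| .
\]
Add blocks to $X$ one at a time and use \eqref{eqn:inOut} and \eqref{eqn:calm}. The angle between the lines of $\inp(X)$ and $\inp(\bar X)$ is then at most
\[
C\sum_{s\ge J}e^{-\beta sm/2+2Lm}\le e^{-\beta Jm/3}.
\]
The same bound holds for the angle between $\out(Y)$ and $\out(\bar Y)$, and for the gap ratios of $X,\bar X,Y,\bar Y$. Since $\|B\|\ge1$ and $\ell\ge\ell_0$, two applications of \eqref{eqn:rankOne} give
\[
\|XBY\|\le e^{-\beta Jm/4}\|X\|\|B\|\|Y\|.
\]

Now rescale $I$ to $[0,1]$, pass to the datum of Claim \ref{claim:polynomial}, and move from a representative to any point of its subinterval. By \eqref{eqn:size} this causes errors of at most $e^{CJm-rm/2}$, which are negligible because $r$ is large in terms of $J$. So, for the datum,
\[
\|XBY\|\le2e^{-\beta Jm/4}\|X\|\|Y\|\qquad\text{on }Z(I).
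\]
The polynomial $B$ has norm at least $e^{-m}$ outside a set of measure $C'e^{-m/r}$. At the remaining points of $Z(I)$ we have $\|XBY\|\le e^{-2\sigma}\|X\|\|B\|\|Y\|$, so each is forward or backward resonant. By symmetry, assume that a subset $Z'\subseteq Z(I)$ of measure at least $1/40$ is forward resonant.

Next we produce separation. Fix a block, starting $C$ times after $k_1^+$, throughout which $\rho_p\ge b^q$ for every representative. We choose $J_1$ so that this block is among the first $J_1$ blocks of $h^+$. Consider a representative. By \eqref{eqn:calm}, the running maximum of $\log\rho_p-(\lambda_1-\eta_0)p$ within this block rises by at least $\eta_0m/4$ during its second half. Each letter $g$ raises it by at most $\log\|g\|_1$. By (G3), the second half contains at least $2c_2m$ steps at which a new maximum is attained. By (G2), at least $c_2m$ of them are tempered. Call these steps \emph{regular} for the representative.

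At a regular step $p$, Lemma \ref{lem:curve} applies with the fixed constant $A$. For earlier steps inside the block, its hypotheses follow from temperedness and maximality. Steps before the block are at distance at least $m/2$ from $p$, and for them the hypotheses follow from \eqref{eqn:size} and \eqref{eqn:calm}. So the representative is the center of an interval, contained in the threefold enlargement of $I$, whose image at step $p$ is almost straight and has a fixed length $1/C_A$. This interval contains the subinterval of the representative, because $r$ is large.

Let $Z_p$ be the union of the subintervals for whose representatives $p$ is regular. Among the intervals just found, select a subcover of $Z_p$ of multiplicity at most $2$. For every $y\in M$ we obtain, in the rescaled parameter,
\[
|\{t\in Z_p:d(\gamma_p(t),y)\le2\delta\}|\le C_A\delta .
\]

Choose $t_1,\ldots,t_Q$ independently and uniformly in $Z'$, and $p$ uniformly in the block. By Jensen's inequality, all $t_i$ lie in $Z_p$ with probability at least $c_2^Q$. Hence the points $\gamma_p(t_i)$ are pairwise $2\delta$-separated with probability at least $c_2^Q-40Q^2C_A\delta\ge c_2^Q/2$, by the choice of $\delta$. So a proportion at least $c_2^Q/4$ of the tuples is $2\delta$-separated at $c_2^Qm/4$ or more steps. At those steps, the orbits starting on the curve of the datum are $\delta$-separated. The forward exceptional tuples thus have measure at least $40^{-Q}c_2^Q/4$, which contradicts Proposition \ref{prop:resonance}.
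\end{proof}

We can now finish the proof of Proposition \ref{prop:fold}. Given $s$ levels that are congruent modulo $r$, Claim \ref{claim:porous} shows that the set of $t$ lying in $Z(I_q(t))$ for all these levels has measure at most $16^{-s}$. By Claim \ref{claim:sound}, each $t\in\mathcal G$ has this property for at least $c_1\ell/2r$ levels in one residue class. Summing over the residue classes and their subsets, we get
\[
|\mathcal G|\le r\,2^{c_1\ell/r+1}\,16^{-c_1\ell/2r}=2r\,2^{-c_1\ell/r}.\qedhere
\]
\end{proof}

\subsection{Joints}

Put $N_0=\lfloor K/3\rfloor$. A time $t$ is \emph{$N$-trapped} if there are $1\le s^-,s^+\le N$ with
\[
\Delta(t-s^-,t)>\eta s^-\qquad\text{and}\qquad\Delta(t,t+s^+)>\eta s^+ .
\]

\begin{lem}\label{lem:joints}
For $N\ge N_0$ we have $e_N\le C'\,\mathbf P(0\text{ is $N$-trapped})+o(1)$.
\end{lem}

\begin{proof}
Put $\kappa=\eta/8L$ and $J_0=\lceil1/\kappa\rceil$, and let $\delta_n=\sqrt{e_{2J_0}}\to0$. We \emph{mark} a time $t$ if it is $N$-trapped, or is the apex of a fold, or has $\Delta(t-J_0,t+J_0)>\delta_n$. The last two events have probability $o(1)$.

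\begin{claim}\label{claim:fewMarks}
If $[a,b]$ has length $\ell\in[J_0,N]$ and contains at most $\kappa\ell$ marked times, then $\Delta(a,b)<\zeta\ell$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $t^+$ be the first time in $[a,b]$ with $\Delta(t^+,b)\le\eta(b-t^+)$, and let $t^-$ be the last with $\Delta(a,t^-)\le\eta(t^--a)$. Every $t$ with $t^-<t<t^+$ is trapped, so $t^+-t^-\le2\kappa\ell$. Hence for every $t\in[a,b]$ within $2\kappa\ell$ of $t^+$, both $\Delta(a,t)$ and $\Delta(t,b)$ are at most $(\eta+8L\kappa)\ell=2\eta\ell$. There are more than $\kappa\ell$ such times. If $\Delta(a,b)\ge\zeta\ell$, each is the apex of a fold, which is a contradiction.
\end{proof}

Call $t\in[0,N]$ a \emph{joint} if every interval $[a,b]\subseteq[0,N]$ with $a\le t\le b$ and $a<b$ contains at most $\kappa(b-a)$ marked times. A joint is not marked. By the Hardy--Littlewood inequality, the number of times in $[0,N]$ that are not joints is at most $C/\kappa$ times the number of marked times.

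Let $t$ be a joint and $0\le i<t<j\le N$. By Claim \ref{claim:fewMarks}, every interval in $[0,N]$ with endpoint $t$ satisfies \eqref{eqn:gap}. When a block is appended to $[t,t+s]$, the factor $\|S\|\|T\|/\|ST\|$ in \eqref{eqn:inOut} is at most $e^{\delta_nm}$ for $s<J_0$, and at most $e^{2Lm}$ in general. In both cases it is at most $e^{\beta sm/4}$. So the line of $\inp(T[t,j])$ is within $Ce^{-\beta m/4}$ of that of $\inp(T[t,t+1])$. The same holds for $\out(T[i,t])$ and $\out(T[t-1,t])$. As $\Delta(t-1,t+1)\le\delta_n$, two applications of \eqref{eqn:rankOne} give
\[
\frac{\|T[i,j]\|}{\|T[i,t]\|\,\|T[t,j]\|}\ge e^{-\delta_nm}-Ce^{-\beta m/4}.
\]
That is, $\Delta(i,j)\le\Delta(i,t)+\Delta(t,j)+o(1)$.

We cut $[0,N]$ at all joints, at a total cost of $o(1)N$. A piece between two adjacent joints $t$ and $t+1$ has deficit at most $\delta_n$. The remaining pieces have total deficit at most $4L$ times the number of times that are not joints. Taking expectations proves the lemma.
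\end{proof}

\begin{cor}\label{cor:start}
$e_{N_0}=o(1)$.
\end{cor}

\begin{proof}
Place time $0$ at the beginning of the word. For each $t\in[0,K-1]$, one of $[t-N_0,t]$ and $[t,t+N_0]$ lies in $[0,K-1]$. By Lemma \ref{lem:covering}, at most $C\Delta(0,K-1)/\eta$ of these times are $N_0$-trapped. Now apply \eqref{eqn:onePeriod} and Lemma \ref{lem:joints}.
\end{proof}

\begin{lem}\label{lem:trapped}
For $N\ge N_0$ we have $\mathbf P(0\text{ is $N$-trapped})\le C'e_N^2+o(1)$.
\end{lem}

\begin{proof}
Outside an event of probability $o(1)$, the following hold.
\begin{itemize}
\item For $s\le N_0$, each of $\Delta(0,s)$, $\Delta(-s,0)$ and $\Delta(1-s,1)$ is at most $\eta s$. This follows from Corollary \ref{cor:start} and \eqref{eqn:maximal}. In particular, block $0$ is good.
\item For every $s$, at most $\eta s/10L$ blocks in $[-s,s]$ are not good. This follows from the maximal ergodic inequality.
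\end{itemize}
Fix the phase, and let $E$ be the set of points with these properties for which $0$ is $N$-trapped. It suffices to show that $\vol(E)\le C'e_N^2$.

For $x\in E$, take the least $s^\pm$ in the definition of trapping. Then $N_0<s^\pm\le N$, and the second property gives
\begin{equation}\label{eqn:failure}
\phi(0,s^+)\le(\chi-\eta/2)s^+,\qquad\phi(-s^-,0)\le(\chi-\eta/2)s^- .
\end{equation}
Round $s^\pm$ up to terms $\hat s^\pm$ of the sequence $\lceil(1+\eta/L)^k\rceil$. By minimality of $s^\pm$, we have $\Delta(0,s)\le C\eta s$ for $1\le s\le\hat s^+$, and $\Delta(-s,1)\le C\eta s$ for $1\le s\le\hat s^-$. Split the terms of the sequence exceeding $N_0$ into $C'$ classes, within each of which distinct terms differ by a factor of at least $8$.

By (G2), each $x\in E$ has at least $m/6$ tempered steps in the middle third of block $0$. So, at the cost of a factor $C'$ in volume, we may assume that the classes of $\hat s^\pm$ are constant on $E$, and that one step $p$ of the middle third is tempered for all $x\in E$.

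We apply Proposition \ref{prop:bridge} with origin at step $p$, with $2A$ in place of $A$, and with $N^\pm(x)$ the numbers of steps from $p$ to the times $\pm\hat s^\pm$. Within $m/3$ steps of $p$, its hypotheses hold because $p$ is tempered. Farther away they follow from Lemma \ref{lem:deficit} and \eqref{eqn:size}, because $\eta$ is small compared with $\eta_0$. We obtain sets $E^\pm$ with $\vol(E)\le C'\vol(E^+)\vol(E^-)$.

Let $y\in E^+$. For some $x\in E$, the value of $\phi(0,s^+)$ on the orbit of $y$ exceeds its value on the orbit of $x$ by at most $3L$, where $s^+=s^+(x)$. By \eqref{eqn:failure}, the orbit of $y$ has $\Delta(0,s^+)\ge\eta s^+/3$. It therefore has $\Delta(t,s^+)\ge\eta(s^+-t)/6$ for all $0\le t\le\eta N_0/12L$. These times represent a proportion at least $1/C'$ of the $K$ phases. By invariance of volume and \eqref{eqn:maximal}, $\vol(E^+)\le C'e_N$. The same argument applies to $E^-$.
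\end{proof}

\subsection{Lyapunov exponents of random diffeomorphisms}

We now combine the two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemmas \ref{lem:joints} and \ref{lem:trapped}, there are a constant $C'$ and numbers $\theta_n\to0$ such that
\[
e_N\le C'e_N^2+\theta_n\qquad\text{for all }N\ge N_0 .
\]
So $e_N$ never lies in $(2\theta_n,1/2C']$. We also have $e_{N_0}=o(1)$ and $e_{N+1}\le e_N+2L/N_0$. For large $n$, induction on $N$ gives $e_N\le2\theta_n$ for all $N\ge N_0$. Hence $\mathbf E\phi(0,N)/N\ge\chi-2\theta_n$.

Put
\[
F_{k,n}(x)=\sum_{l\le k}\Big(\frac1n\lambda_l(w_n,x)-\lambda_l\Big),\qquad1\le k\le d' .
\]
The return maps for the different phases are conjugate to $w_n$ in $\D$. Let $N\to\infty$ through multiples of $K$, and recall that $Km/n\to1$. By \eqref{eqn:W} we get
\begin{equation}\label{eqn:lower}
\sum_{k=1}^{d'}\int F_{k,n}\,d\vol\ge-o(1).
\end{equation}

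On the other hand, by subadditivity and Birkhoff's theorem, $F_{k,n}$ is at most the conditional expectation of
\[
\frac1n\log\|{\wedge^k}Dw_n\|-(\lambda_1+\cdots+\lambda_k)
\]
with respect to the $w_n$-invariant sets. This function tends to $0$ in $L^1(\vol)$, by Oseledets' theorem and \eqref{eqn:size}. So the positive part of each $F_{k,n}$ tends to $0$ in $L^1$. By \eqref{eqn:lower}, so does the negative part. The partial sums with $k\le d'$ determine all exponents linearly, which proves the convergence. The last sentence of the theorem was proved after Lemma \ref{lem:simple}.
\end{proof}

\section{Stochastic flows and random splittings}\label{sec:flows}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The value of the lift of a vector field at a frame is determined by its $1$-jet, and lifting preserves brackets. So the $V_i$ generate jets exactly when their lifts satisfy H\"ormander's bracket condition on every $P^{(Q)}$.

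In case (1), the $C^r$ norms of the time-one map and of its inverse have finite moments of all orders \cite{Kun}. By H\"ormander's theorem, the lifted diffusion on $P^{(Q)}$ has a transition density that is smooth in both variables \cite{IK}. By Scheff\'e's lemma, this density depends continuously in $L^1$ on the starting point. It is therefore uniformly integrable over compact sets of starting points. The inverse of the time-one map has the law of the time-one map for the fields $-V_i$, to which the same argument applies.

In case (2), the moment condition is clear. Fix $\mathbf p\in P^{(Q)}$. By the bracket condition, for some $N$ the map sending the $Ns$ time parameters to $w_N\mathbf p$ is a submersion at some point \cite[Chapters 2 and 3]{Jur}. This persists for nearby $\mathbf p$ and for larger $N$, so one $N$ serves for a given compact set. By analyticity, the map is a submersion at almost every parameter.

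Given $\theta>0$, choose a compact set of parameters of probability greater than $1-\theta$ on which the map is a submersion and the density of the parameters is bounded. The image of this part of the measure has a bounded density, uniformly for starting points near $\mathbf p$. Compactness gives uniform integrability. The inverse maps have the same form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shears}]
The shears are the Hamiltonian flows of multiples of the real and imaginary parts of $\mathsf e_k(x)=e^{2\pi ik\cdot x}$. The Poisson bracket $\{\mathsf e_{k-l},\mathsf e_l\}$ is a nonzero multiple of $\mathsf e_k$ whenever $k\cdot\mathsf Jl\ne0$. We show by induction on the Euclidean norm of $k\neq0$ that the complexified Lie algebra contains $\mathsf e_k$.

If $k\notin\{-1,0,1\}^d$, choose a coordinate $j$ with $|k_j|\ge2$, and let $j'$ be the conjugate coordinate. Let $l$ have $j$-th coordinate equal to the sign of $k_j$. Let its $j'$-th coordinate be $1$ if $k_{j'}=0$ and $0$ otherwise, and let its other coordinates vanish. Then $k\cdot\mathsf Jl\ne0$ and $0<|k-l|<|k|$, which completes the induction.

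Trigonometric polynomials realize all $2$-jets on finite sets, so the Hamiltonian vector fields generate jets. Theorem \ref{thm:B}(2) and Theorem \ref{thm:A} now apply.
\end{proof}

\end{document}
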